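\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{marstrand}{Marstrand's Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
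\newcommand{\bk}{\mathbf k}
\newcommand{\bt}{\mathbf t}
\newcommand{\q}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{Fixed directions and Khintchine's strong uniform distribution
problem for integer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Khintchine conjectured in 1923 that, given a measurable subset $E$ of the
circle, the multiples of almost every real number visit $E$ with frequency
$|E|$. Marstrand (1970) showed that this is false, and that it remains false
when the multipliers are the values of any non-constant integer polynomial.
We solve the corresponding problem in all dimensions, where the multipliers
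are the values of a polynomial matrix $A(\bt)$ in any number of variables.
The conjecture is true for $A(\bt)$ if and only if there is no non-zero
complex vector $\bk$ for which $A(\bt)\bk$ stays on one line through the
origin. For example, it fails for the integers of every number field, but it
holds for integer quaternions. Whenever it is true, it holds with a power
saving, and the convergence extends to all functions in $L\log L$.

The main tool is an \emph{inverse theorem}: an average of toral
homomorphisms of polynomially bounded size has small norm on mean-zero
functions, unless many of them send one direction to one line. This also
proves the conjecture for a large class of sequences with no algebraic
structure.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{The almost everywhere theory}

For integers $n\ge m\ge1$, let $\cM$ be the set of $n\times m$ integer
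matrices of rank $m$. We put $\T=\R/\Z$, write points of $\T^n$ as rows, and
denote Lebesgue measure by $|\cdot|$. Each $A\in\cM$ gives a
measure-preserving map $\x\mapsto\x A$ from $\T^n$ to $\T^m$. For a sequence
$(A_i)_{i\in\N}$ in $\cM$ and $f\in L^1(\T^m)$, let
\[
S_Nf(\x)=\frac1N\sum_{i=1}^N f(\x A_i).
\]
We call $(A_i)$ a \emph{Khintchine sequence} if, for every measurable
$E\subset\T^m$, we have $S_N1_E\to|E|$ almost everywhere.

Khintchine~\cite[1923]{Khintchine} conjectured that $1,2,3,\dots$ is such a
sequence. The question was open for nearly fifty years, and the answer is
negative even for polynomials.

\begin{marstrand}[{\cite[1970]{Marstrand}}]
Let $n=m=1$ and let $p\in\Z[t]$ be non-constant. Then the non-zero values
$p(1),p(2),\dots$ do not form a Khintchine sequence.
\end{marstrand}

\begin{remark*}[On terminology]
The subject is known as \emph{strong uniform distribution}, since arbitrary
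measurable sets take the place of Weyl's intervals. The exceptional null set
is allowed to depend on $E$. As usual, $L\log L$ is the class of functions
with $\int|f|\log(2+|f|)<\infty$.
\end{remark*}

The one-dimensional theory is surveyed in~\cite{ChanNair}. The powers of an
integer $a\ge2$ form a Khintchine sequence by the ergodic theorem, and
Marstrand and Nair~\cite[1990]{Nair} extended this to finitely generated
semigroups of integers. Bourgain~\cite[1988]{Bourgain} disproved Khintchine's
conjecture again with his entropy criterion, and Quas and
Wierdl~\cite[2010]{QW} did so with Rokhlin towers. Guo and
Zhang~\cite[2026]{GZ} have recently added further negative examples. In
higher dimensions, Beck~\cite[2015]{Beck} proved a continuous-time version of
the conjecture. There are also spectral gap and ergodic theorems for groups
of toral automorphisms, due to Furman and Shalom~\cite[1999]{FS}, Gorodnik and
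Nevo~\cite[2010]{GN}, and Bekka and Guivarc'h~\cite[2015]{BeG}. These apply to
random walks and to large balls in a group. They do not decide the question
for polynomial sequences, and we know of no earlier work that does.

We give a complete answer for polynomial sequences. By a \emph{polynomial
matrix} we mean an $n\times m$ matrix $A(\bt)$ of rank $m$ with entries in
$\Z[t_1,\dots,t_r]$. Its \emph{sequence of values} is obtained by listing the
points $\bt\in\N^r$ with $A(\bt)\in\cM$ in order of increasing maximum norm,
with ties broken arbitrarily. A \emph{line} always means a one-dimensional
linear subspace.

\begin{definition}
A non-zero column vector $\bk\in\CC^m$ is a \emph{fixed direction} of
$A(\bt)$ if there is a line $\ell\subset\CC^n$ with $A(\bt)\bk\in\ell$ for
all $\bt$.
\end{definition}

\begin{theorem}\label{thm:poly}
The sequence of values of a polynomial matrix $A(\bt)$ is a Khintchine
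sequence if and only if $A(\bt)$ has no fixed direction. More precisely:
\begin{enumerate}[\upshape(a)]
\item If there is no fixed direction, then $S_Nf\to\int f$ almost everywhere
for every $f\in L\log L$. Moreover, there is $c=c(A)>0$ such that, for every
bounded measurable $f$ and almost every $\x$,
\[
S_Nf(\x)=\int f+O_{f,\x}(N^{-c}).
\]
\item If there is a fixed direction $\bk$, then the sequence is not a
Khintchine sequence. If in addition $A(\bt)\bk$ is non-constant, then there
are open sets $E$ of arbitrarily small measure with $\limsup_N S_N1_E=1$
almost everywhere.
\end{enumerate}
\end{theorem}

\begin{remark*}[Examples]
When $n=m=1$ every direction is fixed, and we recover Marstrand's theorem. A
square matrix $C_0+tC_1$ always has a fixed direction. On the other hand,
\begin{equation}\label{eq:example}
A(t)=\begin{pmatrix}1+t^2&t\\ t&1\end{pmatrix}\in\SL_2(\Z[t])
\end{equation}
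has none, because $A(0)=I$ and the coefficients of $t$ and $t^2$ have no
common eigenvector.

Next let $\mathcal O$ be an order in a finite-dimensional simple $\Q$-algebra,
with basis $\omega_1,\dots,\omega_r$, and let $A(\bt)$ be multiplication by
$\sum t_j\omega_j$ on the torus $(\mathcal O\otimes\R)/\mathcal O$. A fixed
direction is again a common eigenvector, and one exists exactly when the
algebra is a field. So Khintchine's conjecture is true for $\mathcal O$ if
and only if $\mathcal O$ is non-commutative.
\end{remark*}

Part (a) is the main part of the theorem. It comes from the following result,
in which the matrices need not be the values of a polynomial.

\begin{theorem}\label{thm:general}
Let $(A_i)_{i\in\N}$ be a sequence in $\cM$, and let $C\ge1$ and $\delta>0$.
Suppose that the entries of $A_i$ are $O(i^C)$ and that
\begin{equation}\label{eq:noncon}
\#\{i\le N: A_i\bk\in\ell\}\ll N^{1-\delta},
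\end{equation}
uniformly over non-zero $\bk\in\CC^m$ and lines $\ell\subset\CC^n$. Then both
conclusions of Theorem~\ref{thm:poly}(a) hold, with $c=c(n,m,C,\delta)>0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(a)]
A non-zero polynomial of bounded degree has $O(Q^{r-1})$ zeros in
$\{1,\dots,Q\}^r$. Applying this to a minor of $A(\bt)$, we see that the first
$N$ values come from such a box with $Q\ll N^{1/r}$. Given $\bk$ and $\ell$,
some linear form vanishes on $\ell$ but not identically on $A(\bt)\bk$. The
same bound on zeros then gives~\eqref{eq:noncon} with $\delta=1/r$.
\end{proof}

\begin{remark*}
Suppose that $r=1$ and there is no fixed direction. Then $A(t)\bk\in\ell$ has
at most $\deg A$ solutions. So Theorem~\ref{thm:general} applies to $A(t_i)$
for \emph{every} sequence of distinct integers $t_i$ of polynomial growth, for
instance the primes, once the finitely many terms outside $\cM$ are removed.
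\end{remark*}

Two matters are left open. The first is the growth assumption in
Theorem~\ref{thm:general}, which our proof needs but which we expect to be
unnecessary.

\begin{conjecture}
Every sequence in $\cM$ satisfying~\eqref{eq:noncon} is a Khintchine sequence.
\end{conjecture}

The second is whether $L\log L$ can be replaced by $L^1$ in
Theorem~\ref{thm:poly}(a). We can do this for systems of linear forms, where
exact independence is available.

\begin{theorem}\label{thm:forms}
Let $r\ge2$ and $f\in L^1(\T^m)$. Then for almost every $m\times r$ matrix $X$
with entries in $\T$,
\[
\lim_{Q\to\infty}\frac1{Q^r}\sum_{\q\in\{1,\dots,Q\}^r}f(X\q)=\int f.
\]
\end{theorem}

\subsection{An inverse theorem}\label{sec:inverse}

Let $\mu$ be a finitely supported probability measure on $\cM$. Write
$S_\mu f(\x)=\sum_A\mu(A)f(\x A)$, and let $\|S_\mu\|_0$ be the norm of
$S_\mu$ on the functions of mean zero in $L^2(\T^m)$. The quantity
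\[
\beta(\mu)=\max_{\bk,\,\ell}\ \mu\{A:A\bk\in\ell\},
\]
with the maximum over non-zero $\bk\in\CC^m$ and lines $\ell\subset\CC^n$,
records how close $\mu$ comes to having a fixed direction.

When $m=1$ the relation between these two quantities is classical. If $\q$ and
$\q'$ are non-parallel integer vectors, then $\x\q$ and $\x\q'$ are independent
random variables~\cite[Chapter~1, Lemma~9]{Sprindzuk}. So only parallel pairs
contribute to the variance, and $\|S_\mu\|_0^2\le\beta(\mu)$. For general $m$
there may be no independence at all. In~\eqref{eq:example}, any one of the
points $\x A(t)$ determines all the others. Our key result says that,
nevertheless,
\[
\text{\emph{parallel images are the only obstruction to cancellation.}}
\]

\begin{theorem}[Inverse theorem]\label{thm:inverse}
For every $C\ge1$ there is $c=c(n,m,C)>0$ with the following property. If all
entries of all matrices in $\supp\mu$ are at most $\beta(\mu)^{-C}$ in absolute
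value, then
\[
\beta(\mu)\le\|S_\mu\|_0\ll_{n,m,C}\beta(\mu)^c.
\]
\end{theorem}

The bound does not depend on the frequencies present in $f$, and this is why
it applies to arbitrary measurable sets. On the Fourier side, $S_\mu^*S_\mu$ is
the random walk that moves $\bk$ to $B^{-1}A\bk$, where $A$ and $B$ have law
$\mu$. We reduce to the case where this walk acts irreducibly. There we show
that, \emph{from any starting point}, a bounded number of steps increases the
height of the point in projective space with probability $1-O(\beta^c)$. A
symmetric walk with this property has small norm.

\begin{remark*}[On attribution]
We use the flattening method of Bourgain and Gamburd~\cite{BG}, together with
the structure theorem for approximate groups of Breuillard, Green and
Tao~\cite{BGT}. The use of heights to quantify non-amenability is due to
Breuillard~\cite{Breuillard}. Becker and Breuillard~\cite{BB} use it to prove
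uniform spectral bounds for quasi-regular representations of linear groups.
Proposition~\ref{prop:irreducible} below is a statement of that kind, and we
prove the form we need directly. The proof of Theorem~\ref{thm:poly}(b) carries
the Rokhlin tower argument of~\cite{QW} over to number fields.
\end{remark*}

\section{Lemmas}\label{sec:lemmas}

Lemmas~\ref{lem:schur}--\ref{lem:rokhlin} are general facts about random walks
and group actions. All measures on groups of matrices are finitely supported
probability measures, and we regard $\Qb$ as a subfield of $\CC$.

\begin{lemma}\label{lem:schur}
Let $P$ be a symmetric non-negative kernel on a set $\Omega$ with row sums at
most $1$, and let $h:\Omega\to\R$. If
\[
\sum_{\omega':\,h(\omega')\le h(\omega)}P(\omega,\omega')\le\eta
\qquad\text{for all }\omega\in\Omega,
\]
then $P$ has norm at most $2\sqrt\eta$ on $\ell^2(\Omega)$.
\end{lemma}

\begin{proof}
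Let $P_1$ be the part of $P$ where $h(\omega')\le h(\omega)$. Its row sums are
at most $\eta$ and its column sums at most $1$, so $\|P_1\|\le\sqrt\eta$ by
Schur's test. Finally, $P\le P_1+P_1^{\mathsf T}$ entrywise.
\end{proof}

Let $\nu$ be a symmetric measure on a group $\Gamma$ which acts on a set
$\Omega$. We write $\rho_\nu(\Omega)$ for the norm of the self-adjoint operator
$u\mapsto\sum_g\nu(g)\,gu$ on $\ell^2(\Omega)$, with $\rho_\nu(\emptyset)=0$. It
is the supremum of $\sum_g\nu(g)\langle gu,u\rangle$ over unit vectors $u\ge0$.
For a disjoint union of invariant sets, it is the supremum of the norms of the
parts.

\begin{lemma}\label{lem:compare}
\begin{enumerate}[\upshape(i)]
\item If there is an equivariant map $\Omega\to\Omega'$, then
$\rho_\nu(\Omega)\le\rho_\nu(\Omega')$.
\item If $\Omega^{(2)}$ is the set of ordered pairs of distinct points of
$\Omega$, then
\[
\rho_\nu(\Omega)^2\le\rho_\nu(\Omega^{(2)})+\sup_{\omega,\omega'}\nu\{g:g\omega=\omega'\}.
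\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\ge0$ be a unit vector in $\ell^2(\Omega)$. For (i), let $u'(\omega')$ be
the $\ell^2$ norm of $u$ on the fibre over $\omega'$. Then $u'$ is a unit
vector, and $\langle gu,u\rangle\le\langle gu',u'\rangle$ by Cauchy--Schwarz.
For (ii), we have
\[
\Big(\sum_g\nu(g)\langle gu,u\rangle\Big)^2\le\sum_g\nu(g)\langle g(u\otimes u),u\otimes u\rangle .
\]
The pairs in $\Omega^{(2)}$ contribute at most $\rho_\nu(\Omega^{(2)})$ to the
right-hand side. The diagonal contributes
$\sum_{\omega,\omega'}\nu\{g:g\omega=\omega'\}u(\omega)^2u(\omega')^2$, which is
at most the stated supremum.
\end{proof}

Call a measure $\sigma$ on $\PGL_s(\CC)$ \emph{$\eps$-diffuse} if it gives mass
at most $\eps$ to every linear hyperplane in the space of complex $s\times s$
matrices. Multiplication by an invertible matrix permutes these hyperplanes, so
every convolution power of an $\eps$-diffuse measure is $\eps$-diffuse.

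\begin{lemma}[Flattening]\label{lem:flat}
For $s\ge2$ there is $c_s>0$ such that every symmetric $\eps$-diffuse measure
$\sigma$ on $\PGL_s(\CC)$ satisfies
$\|\sigma*\sigma\|_2\ll_s\eps^{c_s}\|\sigma\|_2$.
\end{lemma}

\begin{proof}
We combine three known results. Here $M\ge2$, and an \emph{$M$-approximate
group} is a finite symmetric set $Y$, containing the identity, such that $YY$
is covered by $M$ translates of $Y$.
\begin{itemize}
\item If a symmetric measure $\sigma$ on a group has
$\|\sigma*\sigma\|_2>\|\sigma\|_2/M$, then $\sigma(gY)\ge M^{-O(1)}$ for some
$g$ and some $M^{O(1)}$-approximate group $Y$. This is the weighted
Balog--Szemer\'edi--Gowers lemma \cite[\S1.4]{Tao}.
\item An $M$-approximate group in $\GL_D(\CC)$ is covered by $M^{O_D(1)}$ left
cosets of a nilpotent subgroup \cite[Theorem~2.5]{BGT}. The same then holds in
$\PGL_s(\CC)$, which embeds in $\GL_{s^2}(\CC)$.
\item A solvable subgroup of $\GL_s(\CC)$ has a triangularizable subgroup of
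index $O_s(1)$. This is Mal'cev's theorem \cite[Theorem~3.6]{Wehrfritz}.
\end{itemize}
Take $M=2\|\sigma\|_2/\|\sigma*\sigma\|_2$. By the first two results, some left
coset of a nilpotent subgroup has mass at least $M^{-O_s(1)}$. The preimage of
this subgroup in $\GL_s(\CC)$ is solvable. By the third result, the coset is
covered by $O_s(1)$ sets $\{g:gp=p'\}$ with $p,p'\in\PP^{s-1}(\CC)$. Each of
these sets lies in a hyperplane, because $s\ge2$. Hence
$M^{-O_s(1)}\ll_s\eps$.
\end{proof}

\begin{lemma}\label{lem:rokhlin}
Let a countable abelian group $\Gamma$ act on a standard probability space,
preserving the measure and freely outside a null set. Let $\chi:\Gamma\to\R$ be
a homomorphism, let $F\subset\Gamma$ be finite, and let $\eta>0$. Then there is
a measurable real function $\theta$ such that, for all $z$ outside a set of
measure at most $\eta$,
\[
\theta(\gamma z)=\theta(z)+\chi(\gamma)\qquad\text{for all }\gamma\in F.
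\]
\end{lemma}

\begin{proof}
Outside a null set, the orbit relation is an increasing union of Borel
equivalence relations with finite classes~\cite{OW}. Choose one of them under
which $z$ is equivalent to every $\gamma z$, $\gamma\in F$, with probability at
least $1-\eta$. Select a point $z^*$ in the class of each $z$, measurably and
depending only on the class. Put $\theta(z)=\chi(\gamma)$, where
$z=\gamma z^*$.
\end{proof}

The remaining lemmas concern integer matrices and heights. Call a measure $\mu$
on $\cM$ \emph{$\eps$-spread} if every complex polynomial of degree at most $2m$
in the matrix entries either vanishes on all of $\supp\mu$ or vanishes with
probability at most $\eps$. Let $R=R(n,m)$ be the dimension of the space of
these polynomials.

\begin{lemma}\label{lem:spread}
Let $\mu$ be a measure on $\cM$ and let $0<\eps<1$.
\begin{enumerate}[\upshape(i)]
\item The support of $\mu$ can be partitioned into one set of mass at most
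$\eps$ and several sets of mass at least $\eps^{R+1}$, on each of which the
conditional measure is $\eps$-spread.
\item Suppose that $\mu$ is $\eps$-spread. Let $F$ be a polynomial in $j$
matrices, of degree at most $2m$ in each, which does not vanish identically on
$(\supp\mu)^j$. Then $\mu^{\otimes j}\{F=0\}\le j\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\cB\subset\supp\mu$ have mass greater than $\eps$. If the conditional
measure on $\cB$ is not $\eps$-spread, replace $\cB$ by its intersection with
the zero set of an offending polynomial. This keeps more than a proportion
$\eps$ of the mass, and it strictly enlarges the space of polynomials of degree
at most $2m$ vanishing on $\cB$. After at most $R$ steps we reach a set of the
required kind. Remove it from the support, and repeat while the remaining mass
exceeds $\eps$.

(ii) Start from a point of $(\supp\mu)^j$ where $F\neq0$, and replace its
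coordinates one at a time by independent random matrices of law $\mu$. At each
step, a non-zero value of $F$ becomes zero with probability at most $\eps$.
\end{proof}

The next lemma shows that a fixed direction comes from a number field.

\begin{lemma}\label{lem:field}
Let $\mathcal C$ be a finite set of rational $n\times m$ matrices and let
$A_0\in\cM$. Suppose that $\bk\in\CC^m$ is non-zero and that
$B\bk=\lambda_BA_0\bk$ for all $B\in\mathcal C$, where $\lambda_B\in\CC$. Then
the $\lambda_B$ generate a number field $K$, and there is an injective
$\Q$-linear map $\iota:K\to\Q^m$ with
\[
B\,\iota(\xi)=A_0\,\iota(\lambda_B\xi)\qquad(B\in\mathcal C,\ \xi\in K).
\]
\end{lemma}

\begin{proof}
Multiplying by a rational left inverse of $A_0$ shows that $\lambda_B$ is an
eigenvalue of a rational matrix, so $K$ is a number field. The linear equations
$B\bk=\lambda_BA_0\bk$ have coefficients in $K$, so they have a non-zero
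solution $\bk'\in K^m$. Put $\iota(\xi)=\Tr_{K/\Q}(\xi\bk')$, with the trace
taken in each coordinate. This map is non-zero and satisfies the stated
identity. Since $A_0$ is injective, the identity shows that $\ker\iota$ is
stable under multiplication by each $\lambda_B$. So $\ker\iota$ is a proper
ideal of $K$, and is therefore zero.
\end{proof}

We recall the definition of height. Let $Z$ be a non-zero vector or matrix over
a number field $L$. For each place $v$ of $L$, let $|\cdot|_v$ extend the usual
real or $p$-adic absolute value on $\Q$. Let $\|Z\|_v$ be the Euclidean norm of
the entries if $v$ is archimedean, and their maximum norm otherwise. These norms
are submultiplicative. \emph{Every sum $\sum_v$ is weighted by
$[L_v:\Q_v]/[L:\Q]$}, so that the archimedean places have total weight $1$. The
\emph{height}
\[
h(Z)=\sum_v\log\|Z\|_v\ge0
\]
does not depend on $L$, and by the product formula it is unchanged when $Z$ is
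multiplied by a non-zero scalar. So it is defined on $\PP^{s-1}(\Qb)$ and on
$\PGL_s(\Qb)$. The formula for the adjugate matrix gives
\begin{equation}\label{eq:inverseheight}
h(g)+h(g^{-1})\le s\,h(g)+O_s(1)\qquad(g\in\PGL_s(\Qb)).
\end{equation}

We will pass to subquotients of $\Qb^m$ by subspaces whose heights are unknown.
Traces allow us to do this without losing control of the matrices.

\begin{lemma}\label{lem:model}
Let $\cG$ be a set of integer $m\times m$ matrices with entries at most $H\ge2$
in absolute value. Let $V'\subset V\subset\Qb^m$ be $\cG$-invariant subspaces,
and let $U=V/V'$ have dimension $s\ge2$. Suppose that the induced maps
$\overline G$, $G\in\cG$, are non-zero and span $\End(U)$. Then there are a
number field $L$ of degree at most $m^2$ and a basis of $U$ in which every
$\overline G$ has entries in $L$ and height $O_m(\log H)$.
\end{lemma}

\begin{proof}
Call an algebraic integer \emph{small} if all its conjugates have absolute value
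at most $H^{O_m(1)}$. Let $\mathcal R$ be the ring generated by $\cG$ and $I$,
and put $\chi(Z)=\tr\overline Z$ for $Z\in\mathcal R$. The $\mathcal R$-module
$U$ is simple. Since $\mathcal R$ consists of rational matrices, every Galois
conjugate of $\chi$ is the character of a composition factor of $\Qb^m$. There
are at most $m$ such characters, so the values of $\chi$ generate a field $L_0$
of degree at most $m$. The eigenvalues of $\overline Z$ are eigenvalues of $Z$.
Hence they, and $\chi(Z)$, are small whenever $Z$ has entries of size at most
$H^{O_m(1)}$.

Choose $G_1,\dots,G_{s^2}\in\cG$ whose images form a basis of $\End(U)$. The
discriminant of the characteristic polynomial of $\sum c_i\overline G_i$ is a
non-zero polynomial in the $c_i$ of degree less than $s^2$. So there are
integers $0\le c_i\le s^2$ such that, for $Z_0=\sum c_iG_i$, the map
$\overline Z_0$ has distinct eigenvalues. Its characteristic polynomial has
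coefficients in $L_0$, by Newton's identities. Write it as $(T-\lambda)q(T)$,
and put $L=L_0(\lambda)$. Then $q$ has small coefficients in $L$, and
$\pi=q(\overline Z_0)$ has rank one. Write $\pi(u)=\phi(u)u_0$, with $u_0\in U$
and $\phi\in U^*$.

Choose $X_1,\dots,X_s$ and $Y_1,\dots,Y_s$ among the $\overline G_i$ so that the
$X_iu_0$ form a basis of $U$ and the $\phi\circ Y_j$ form a basis of $U^*$. For
$Z\in\cG\cup\{I\}$, let $\Phi(Z)$ be the matrix with entries
\[
\Phi(Z)_{ji}=\phi(Y_j\overline ZX_iu_0)=\tr\big(q(\overline Z_0)Y_j\overline ZX_i\big).
\]
Expanding $q$, we see that these entries are small elements of $L$. The matrix
of $\overline G$ in the basis $(X_iu_0)$ is $\Phi(I)^{-1}\Phi(G)$. It is
proportional to $\adj(\Phi(I))\Phi(G)$, whose entries are small, so its height
is $O_m(\log H)$.
\end{proof}

A matrix $g$ of large height can lower the height of a point that is badly
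placed for it. The next lemma says that one random step almost always moves the
point out of such a position. There is no restriction on the height of the
point.

\begin{lemma}[Height increase]\label{lem:increase}
For $s\ge2$ there is a constant $C_s$ with the following property. Let $\sigma$
be an $\eps$-diffuse measure on $\PGL_s(\Qb)$, supported on elements of height
at most $h_0$, where $h_0\ge1$. If $g\in\PGL_s(\Qb)$ has $h(g)\ge C_sh_0$, then
for every $p\in\PP^{s-1}(\Qb)$,
\[
\sigma\{w:h(gwp)\le h(p)\}\le C_s\eps.
\]
\end{lemma}

\begin{proof}
Let $\bk$ represent $p$, and work in a number field over which $\bk$, $g$ and
$\supp\sigma$ are defined. For an invertible matrix $Z$ put
$a_v(Z)=\log(\|Z\|_v\|Z^{-1}\|_v)\ge0$, and let
\[
b_v(w)=\log\frac{\|g\|_v\|w\|_v\|\bk\|_v}{\|gw\bk\|_v}.
\]
Submultiplicativity gives $0\le b_v(w)\le a_v(g)+a_v(w)$. Put $d=s^2$.

We first claim that any linearly independent $w_1,\dots,w_d\in\supp\sigma$
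satisfy
\begin{equation}\label{eq:upper}
\sum_v\min_ib_v(w_i)\le dh_0+\log(sd).
\end{equation}
Let $\Delta\neq0$ be the determinant of $w_1,\dots,w_d$, viewed as vectors of
length $d$, and put $D_v=|\Delta|_v^{-1}\prod_i\|w_i\|_v$. By Cramer's rule and
Hadamard's inequality, each matrix unit can be written as $E_{jl}=\sum c_iw_i$
with $|c_i|_v\|w_i\|_v\le D_v$. At a non-archimedean place it follows that
\[
\|g\|_v\|\bk\|_v=\max_{j,l}\|gE_{jl}\bk\|_v\le D_v\max_i\frac{\|gw_i\bk\|_v}{\|w_i\|_v},
\]
that is, $\min_ib_v(w_i)\le\log D_v$. At an archimedean place the first step
loses a factor of at most $s$, and the second a factor of at most $d$. Summing
over $v$ and applying the product formula to $\Delta$ proves~\eqref{eq:upper}.

Now let $\cB$ be the set of $w\in\supp\sigma$ with $h(gwp)\le h(p)$, and suppose
that $\sigma(\cB)>C_s\eps$. Put $M=\sum_va_v(g)$ and
$b_v'(w)=\min\{b_v(w),a_v(g)\}$. If $C_s$ is large,
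then~\eqref{eq:inverseheight} gives $h(g)\le M\le2s\,h(g)$, and also
$\sum_va_v(w)\le h(g)/2$ on $\supp\sigma$. So for $w\in\cB$,
\[
\sum_vb_v'(w)\ge\big(h(g)+h(w)+h(p)-h(gwp)\big)-\sum_va_v(w)\ge\frac{h(g)}2\ge\frac M{4s}.
\]
Choose $w_1,\dots,w_d$ independently according to $\sigma$ conditioned on $\cB$.
The minimum of numbers in $[0,1]$ is at least their product. Together with
Jensen's inequality, this gives
\[
\EE\sum_v\min_ib_v'(w_i)\ge\sum_{v:\,a_v(g)>0}a_v(g)\left(\frac{\EE\,b_v'(w_1)}{a_v(g)}\right)^{d}\ge\kappa M,
\qquad\kappa:=(4s)^{-d}.
\]
The sum on the left never exceeds $M$, so it is at least $\kappa M/2$ with
probability at least $\kappa/2$. On the other hand, $\sigma$ is $\eps$-diffuse,
so the $w_i$ are linearly dependent with probability at most
$d\eps/\sigma(\cB)<d/C_s$. If $C_s>2d/\kappa$, there is therefore a linearly
independent choice with
\[
\sum_v\min_ib_v(w_i)\ge\frac{\kappa M}2\ge\frac{\kappa C_sh_0}2.
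\]
For large $C_s$ this contradicts~\eqref{eq:upper}.
\end{proof}

\section{Proof of Theorem~\ref{thm:inverse}}

\begin{proposition}[Irreducible case]\label{prop:irreducible}
Let $s\ge2$, let $C,D\ge1$, and let $0<\eps<1/3$. Let $L$ be a number field of
degree at most $D$, and let $\sigma$ be a symmetric $\eps$-diffuse measure on
$\PGL_s(L)$, supported on elements of height at most $C\log(1/\eps)$. Then
\[
\rho_\sigma\big(\PP^{s-1}(\Qb)\big)\ll\eps^c,
\]
where $c>0$ and the implied constant depend only on $s$, $C$ and $D$.
\end{proposition}

\begin{proof}
Put $h_0=C\log(1/\eps)\ge1$. Scale an element of $\PGL_s(L)$ of height less than
$C_sh_0$ so that one entry is $1$. Every entry is then an algebraic number of
degree at most $D$ and logarithmic Weil height at most $C_sh_0$. Its minimal
polynomial over $\Z$ has coefficients of size at most $(2\exp(C_sh_0))^D$. Hence
there are at most $\eps^{-B}$ such elements, for some $B=B(s,C,D)$.

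Choose an integer $i$ with $ic_s\ge B+1$, and put $j=2^i$. Applying
Lemma~\ref{lem:flat} $i$ times, we obtain
\[
\max_g\sigma^{*j}(g)\le\|\sigma^{*j}\|_2\ll\eps^{B+1}.
\]
So an element $g$ of law $\sigma^{*j}$ has $h(g)\ge C_sh_0$ with probability
$1-O(\eps)$. If $w$ is independent of $g$ and has law $\sigma$, then $gw$ has
law $\sigma^{*(j+1)}$. Lemma~\ref{lem:increase} now gives
\[
\sigma^{*(j+1)}\{\gamma:h(\gamma p)\le h(p)\}\ll\eps
\qquad\text{for every }p\in\PP^{s-1}(\Qb).
\]
By Lemma~\ref{lem:schur}, the operator defined by $\sigma^{*(j+1)}$ has norm
$O(\sqrt\eps)$. This operator is the $(j+1)$th power of the self-adjoint
operator defined by $\sigma$, so we may take $c=1/(2j+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Write $\beta=\beta(\mu)$ and $e(u)=\exp(2\pi iu)$. The operator $S_\mu$ sends
the character $e(\y\bk)$ to $\sum_A\mu(A)e(\x A\bk)$. By Parseval's identity,
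$\|S_\mu\|_0$ is the norm of
\[
T_\mu:\ell^2(\Q^m\setminus\{0\})\to\ell^2(\Q^n),\qquad
T_\mu\delta_\bk=\sum_A\mu(A)\delta_{A\bk}.
\]
Here we may use rational frequencies in place of integer ones, since finitely
many rational vectors have a common denominator.

For the lower bound, choose $\bk$ and $\ell$ such that
$\mathcal C=\{A\in\supp\mu:A\bk\in\ell\}$ has mass $\beta$. Apply
Lemma~\ref{lem:field} with any $A_0\in\mathcal C$. The numbers $\lambda_A$ are
non-zero. Since $K^\times$ is abelian, for each $\eta>0$ it has a finite
non-empty subset $F$ with $\#(F\cap\lambda_AF)\ge(1-\eta)\#F$ for all
$A\in\mathcal C$. Then
\[
\langle T_\mu1_{\iota(F)},1_{A_0\iota(F)}\rangle\ge\beta(1-\eta)\#F,
\]
and so $\|T_\mu\|\ge\beta$.

For the upper bound we may assume that $\beta$ is small in terms of $n$ and $m$.
Constants may depend on $n$, $m$ and $C$, and the value of $c>0$ may change from
line to line.

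\medskip\noindent\emph{Step 1: Reduction to a spread measure.}
Put $\eps=\beta^{1/(R+2)}$ and apply Lemma~\ref{lem:spread}(i). Each of the
resulting conditional measures $\mu'$ has
$\beta(\mu')\le\beta\eps^{-R-1}=\eps$. Also
$\|T_\mu\|\le\eps+\max_{\mu'}\|T_{\mu'}\|$, by the triangle inequality. So it is
enough to prove that $\|T_\mu\|\ll\eps^c$ when
\begin{equation}\label{eq:standing}
\mu\text{ is $\eps$-spread},\qquad\beta(\mu)\le\eps,\qquad
\text{all entries have size at most }\eps^{-O(1)}.
\end{equation}
Let $A$ and $B$ be independent with law $\mu$. The operator $P=T_\mu^*T_\mu$ has
the symmetric kernel
\[
P(\bk,\bk')=\Pr(A\bk=B\bk').
\]
It describes a walk which moves from $\bk$ to $B^{-1}A\bk$ if $A\bk\in B\Q^m$,
and is killed otherwise.

\medskip\noindent\emph{Step 2: Reduction to square matrices.}
Define subspaces of $\Q^m$ by $W_0=\Q^m$ and
\[
W_{i+1}=\{\bk:A\bk\in BW_i\text{ for all }A,B\in\supp\mu\}.
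\]
They decrease, and they are constant from the first repetition onwards. So
$W:=W_m=W_{m+1}$, and comparing dimensions gives $AW=BW$ for all
$A,B\in\supp\mu$. The walk never leaves $W$, and by symmetry it never enters $W$
from outside.

Let $\bk\notin W_{i+1}$, and let $\mathbf w_1,\dots,\mathbf w_l$ be a basis of
$W_i$. The condition $A\bk\in BW_i$ says that
\[
A\bk\wedge B\mathbf w_1\wedge\dots\wedge B\mathbf w_l=0.
\]
This fails for some $A,B\in\supp\mu$, so by Lemma~\ref{lem:spread}(ii) it has
probability at most $2\eps$. Thus, except with probability $2\eps$, a walk
outside $W_{i+1}$ is either killed or moves to a point outside $W_i$. There are
no points outside $W_0$. Hence a walk that starts outside $W$ survives $m$ steps
with probability at most $2m\eps$. By Schur's test, $P^m$ has norm at most
$2m\eps$ on $\ell^2(\Q^m\setminus W)$, so $P$ has norm $O(\eps^{1/m})$ there.

If $W=0$ we are done. Otherwise, let $\nu$ be the law of $B^{-1}A\in\GL(W)$,
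which is symmetric, and let $\Gamma$ be the group generated by its support. The
norm of $P$ on $\ell^2(W\setminus\{0\})$ is $\rho_\nu(W\setminus\{0\})$. Put
$V=W\otimes\Qb$. By Lemma~\ref{lem:compare}(i), it remains to prove that
\begin{equation}\label{eq:goal}
\rho_\nu(\PP(V))\ll\eps^c.
\end{equation}
Fix a composition series $0=V_0\subset V_1\subset\dots\subset V_k=V$ for the
action of $\Gamma$. Note that $k\le m$.

\medskip\noindent\emph{Step 3: Factors of dimension at least two.}
Suppose that $U=V_i/V_{i-1}$ has dimension $s\ge2$. The integer matrix
\[
G(A,B)=\adj(B^{\mathsf T}B)B^{\mathsf T}A
\]
has degree less than $2m$ in $B$ and degree one in $A$. On $W$ it equals
$\det(B^{\mathsf T}B)\,B^{-1}A$, and this determinant is non-zero. In
particular, it preserves $V_i$ and $V_{i-1}$.

Let $\mathcal E_j\subset\End(U)$ be the span of the maps induced by products of
$j$ matrices $G(A,B)$ with $A,B\in\supp\mu$. Since $G(A,A)$ is a non-zero
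scalar, these spaces increase with $j$, and they are constant from the first
repetition onwards. So for $J=m^2$ the space $\mathcal E_J$ is an algebra
containing the image of $\Gamma$. As $U$ is irreducible, Burnside's theorem
gives $\mathcal E_J=\End(U)$.

Let $\sigma$ be the image of $\nu^{*J}$ in $\PGL(U)$. It is the law of the class
of the map induced by
\[
G(A_1,B_1)\cdots G(A_J,B_J),
\]
where all $2J$ matrices are independent with law $\mu$. A non-zero linear form
on $\End(U)\otimes\CC$, evaluated at this induced map, is a linear form in the
entries of the product. It is therefore a polynomial of degree at most $2m$ in
each of the $2J$ matrices. It does not vanish identically on $(\supp\mu)^{2J}$,
because $\mathcal E_J=\End(U)$. By Lemma~\ref{lem:spread}(ii), $\sigma$ is
$2J\eps$-diffuse.

Apply Lemma~\ref{lem:model} to the set of these products, whose entries have
size at most $\eps^{-O(1)}$ by~\eqref{eq:standing}. In a suitable basis,
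$\sigma$ is supported on elements of $\PGL_s(L)$ of height $O(\log(1/\eps))$,
where $[L:\Q]\le m^2$. Proposition~\ref{prop:irreducible} now applies. Since
$\rho_\nu(\PP(U))^J=\rho_\sigma(\PP(U))$, we obtain
\begin{equation}\label{eq:factor}
\rho_\nu(\PP(U))\ll\eps^c.
\end{equation}

\medskip\noindent\emph{Step 4: Induction along the composition series.}
Put $\rho_i=\rho_\nu(\PP(V_i))$ and $\Omega_i=\PP(V_i)\setminus\PP(V_{i-1})$.
Then $\rho_0=0$ and $\rho_i=\max\{\rho_{i-1},\rho_\nu(\Omega_i)\}$.

If $\dim V_i/V_{i-1}\ge2$, then $\Omega_i$ maps equivariantly to
$\PP(V_i/V_{i-1})$. So $\rho_\nu(\Omega_i)\ll\eps^c$, by
Lemma~\ref{lem:compare}(i) and~\eqref{eq:factor}.

If $\dim V_i/V_{i-1}=1$, then the projective line through two distinct points of
$\Omega_i$ meets $\PP(V_{i-1})$ in exactly one point. This defines an
equivariant map $\Omega_i^{(2)}\to\PP(V_{i-1})$. Furthermore, $B^{-1}A$ sends
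$[\bk]$ to $[\bk']$ exactly when $A\bk$ lies on the line spanned by $B\bk'$. For
each fixed $B$, this has probability at most $\beta(\mu)\le\eps$. The two parts
of Lemma~\ref{lem:compare} therefore give
\[
\rho_\nu(\Omega_i)^2\le\rho_{i-1}+\eps.
\]

In both cases a bound $\rho_{i-1}\ll\eps^c$ yields a bound of the same form for
$\rho_i$. After at most $m$ steps we reach~\eqref{eq:goal}, which proves the
theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\mu_N=N^{-1}\sum_{i\le N}\delta_{A_i}$. By~\eqref{eq:noncon} we have
$\beta(\mu_N)\ll N^{-\delta}$. So for large $N$, the entries of $A_1,\dots,A_N$
have size at most $\beta(\mu_N)^{-2C/\delta}$. Theorem~\ref{thm:inverse} gives
$\tau=\tau(n,m,C,\delta)>0$ such that
\begin{equation}\label{eq:decay}
\Big\|S_Nf-\int f\Big\|_2\ll N^{-\tau}\|f\|_2\qquad(f\in L^2(\T^m)).
\end{equation}

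First let $f$ be bounded. Put $a=\lceil2/\tau\rceil$ and $N_j=j^a$.
By~\eqref{eq:decay}, the series $\sum_jj^2\|S_{N_j}f-\int f\|_2^2$ converges, so
$S_{N_j}f=\int f+O(1/j)$ almost everywhere. For $N_j\le N<N_{j+1}$ we have
$|S_Nf-S_{N_j}f|\ll\|f\|_\infty/j$. This proves the error term, with $c=1/a$.

Now let $f\in L\log L$. We may assume that $f\ge0$. Fix $\kappa>1$, and put
$N_j=\lceil\kappa^j\rceil$ and $f_j=\min\{f,N_j^\tau\}$. Then
$\|f_j\|_2^2\le N_j^\tau\|f\|_1$, so~\eqref{eq:decay} gives
\[
\sum_j\Big\|S_{N_j}f_j-\int f_j\Big\|_2^2\ll\|f\|_1\sum_jN_j^{-\tau}<\infty.
\]
Also,
\[
\sum_j\|S_{N_j}(f-f_j)\|_1\le\int f\cdot\#\{j:N_j^\tau<f\}\ll_\kappa\int f\log(2+f)<\infty.
\]
Since $\int f_j\to\int f$, it follows that $S_{N_j}f\to\int f$ almost
everywhere. The sums $NS_Nf$ increase with $N$, so almost everywhere
\[
\kappa^{-1}\int f\le\liminf_{N\to\infty}S_Nf\le\limsup_{N\to\infty}S_Nf\le\kappa\int f.
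\]
Letting $\kappa$ decrease to $1$ along a sequence finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:poly}(b)}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(b)]
Choose $\bt_0\in\Z^r$ with $A_0=A(\bt_0)\in\cM$. Since $\bk$ is a fixed
direction, we have $A(\bt)\bk=\lambda(\bt)A_0\bk$ for a polynomial $\lambda$
with $\lambda(\bt_0)=1$. Apply Lemma~\ref{lem:field} to the coefficient matrices
of $A(\bt)$. It shows that the coefficients of $\lambda$ generate a number field
$K\subset\CC$, and it provides an injective linear map $\iota:K\to\Q^m$ with
\begin{equation}\label{eq:intertwine}
A(\bt)\,\iota(\xi)=A_0\,\iota(\lambda(\bt)\xi)\qquad(\bt\in\Z^r,\ \xi\in K).
\end{equation}

If $\lambda$ is constant, take a non-zero integer vector $\bk_0\in\iota(K)$, and
let $E=\{\y:\y\bk_0\in[0,1/2)\bmod1\}$. Then $|E|=1/2$, whereas
$S_N1_E(\x)=1_E(\x A_0)\in\{0,1\}$ for all $N$. So the sequence is not a
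Khintchine sequence.

Suppose from now on that $d=\deg\lambda\ge1$. Let $\cT_Q$ be the set of
$\bt\in\{1,\dots,Q\}^r$ with $A(\bt)\in\cM$, and note that $\lambda(\bt)\neq0$ on
$\cT_Q$. We will prove the following claim.

\begin{quote}
For every $0<\eta<1$ and every $Q_0$ there is a Borel set $E\subset\T^m$ with
$|E|\le2\eta$ and the following property. For each $\x$ outside a set of measure
at most $2\eta$, there is $Q\ge Q_0$ such that $\x A(\bt)\in E$ for at least
$(1-\eta)\#\cT_Q$ points $\bt\in\cT_Q$.
\end{quote}

This is enough. Indeed, given $0<\eps<1$, apply the claim with
$\eta=2^{-j-2}\eps$ and $Q_0=j$ for each $j\ge1$. The resulting sets all lie in
one open set $E$ of measure less than $\eps$. By the Borel--Cantelli lemma,
$\limsup_NS_N1_E=1$ almost everywhere.

To prove the claim, note that $Q^{-d}\lambda(Q\mathbf u)$ converges uniformly on
$[0,1]^r$ to the leading form of $\lambda$, whose zero set is closed and null.
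Hence there is $D\ge d$ such that, for all large $Q$,
\begin{equation}\label{eq:size}
\big|\log|\lambda(\bt)|-d\log Q\big|\le D
\quad\text{for at least $(1-\eta)\#\cT_Q$ points }\bt\in\cT_Q.
\end{equation}
We may assume that this holds for all $Q\ge Q_0$. Put $M=4D/\eta$, choose $Q_1$
with $d\log(Q_1/Q_0)\ge M$, and let $F=\lambda(\cT_{Q_1})\subset K^\times$.

We first build the set in the compact group $\widehat K$ of characters of the
discrete additive group $K$. The group $K^\times$ acts on $\widehat K$ by
$(\gamma z)(\xi)=z(\gamma\xi)$, and this action preserves Haar measure. It is
free away from the trivial character, because $(\gamma-1)K=K$ for
$\gamma\neq1$. By Lemma~\ref{lem:rokhlin} there is a measurable function
$\theta$ such that
\begin{equation}\label{eq:theta}
\theta(\gamma z)=\theta(z)+\log|\gamma|\qquad(\gamma\in F)
\end{equation}
outside a set of measure at most $\eta$. Averaging over $a\in[0,M]$, we find $a$
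for which
\[
E_0=\{z:\theta(z)\in[a-2D,a+2D]+M\Z\}
\]
has measure at most $4D/M=\eta$.

Let $z$ satisfy~\eqref{eq:theta}. As $Q$ runs from $Q_0$ to $Q_1$, the number
$\theta(z)+d\log Q$ travels a distance at least $M$ in steps of length at most
$D$. So for some such $Q$ it is within $D$ of $a+M\Z$. By~\eqref{eq:size}, we
then have $\lambda(\bt)z\in E_0$ for at least $(1-\eta)\#\cT_Q$ points
$\bt\in\cT_Q$.

The restrictions of $z$ to finitely generated subgroups generate the Borel
$\sigma$-algebra of $\widehat K$. So there are a finitely generated subgroup
$\Lambda_0\subset K$ and a Borel set $Y\subset\widehat\Lambda_0$ such that
$E_1=\{z:z|_{\Lambda_0}\in Y\}$ differs from $E_0$ by a set of measure at most
$\eta/\#F$. The set $E_1$ has measure at most $2\eta$. The conclusion of the
previous paragraph holds with $E_1$ in place of $E_0$, for all $z$ outside a set
of measure at most $2\eta$.

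It remains to return to the torus. Let
$\Lambda=\Lambda_0+\sum_{\gamma\in F}\gamma\Lambda_0$. After multiplying $\iota$
by a positive integer, we may assume that $\iota(\Lambda)\subset\Z^m$. For
$\y\in\T^m$, define $z_\y\in\widehat\Lambda$ by $z_\y(\xi)=e(\y\,\iota(\xi))$.
Since $\iota$ is injective, the homomorphism $\y\mapsto z_\y$ is onto, so it
carries Lebesgue measure to Haar measure. Thus
\[
E=\{\y\in\T^m:z_\y|_{\Lambda_0}\in Y\}
\]
has the same measure as $E_1$. By~\eqref{eq:intertwine},
\[
z_{\x A(\bt)}(\xi)=z_{\x A_0}(\lambda(\bt)\xi)\qquad(\xi\in\Lambda_0,\ \bt\in\cT_{Q_1}).
\]
Both $z_{\x A_0}$ and $z|_\Lambda$ are uniformly distributed in
$\widehat\Lambda$. Hence the events $\{\x A(\bt)\in E\}$, $\bt\in\cT_{Q_1}$, have
the same joint distribution as the events $\{\lambda(\bt)z\in E_1\}$. This
proves the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:forms}}

As in proofs of the Khintchine--Groshev theorem~\cite{Sprindzuk,AR}, we use the
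independence of non-parallel vectors, and treat parallel vectors through their
greatest common divisors. Etemadi's theorem~\cite{Etemadi} states that the strong
law of large numbers holds for identically distributed integrable random
variables which are pairwise independent. We also need the corresponding maximal
inequality, which follows from the same truncation argument.

\begin{proposition}\label{prop:maximal}
Let $\xi_1,\xi_2,\ldots\ge0$ be pairwise independent and identically
distributed, with mean $1$. Then for every $u>0$,
\[
\Pr\Big(\sup_N\frac1N\sum_{i\le N}\xi_i>2u+2\Big)\le\frac3u.
\]
\end{proposition}

\begin{proof}
Put $\xi_i'=\xi_i1_{\xi_i\le ui}$. The probability that $\xi_i'\neq\xi_i$ for
some $i$ is at most $\sum_i\Pr(\xi_1>ui)\le1/u$. By Chebyshev's inequality,
\[
\sum_{j\ge0}\Pr\Big(\sum_{i\le2^j}\xi_i'>(u+1)2^j\Big)
\le\frac1{u^2}\,\EE\Big(\xi_1^2\sum_{j\ge0:\,u2^j\ge\xi_1}2^{-j}\Big)\le\frac2u.
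\]
Outside these events, the supremum is at most $2u+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
We may assume that $f\ge0$ and $\int f=1$. List the primitive vectors of $\N^r$
as $\q_1,\q_2,\dots$ in order of increasing maximum norm, and let $\Pi(Q)$ be
the number of them with norm at most $Q$. Then $\Pi(Q)\le Q^r$ and
$\Pi(Q)\sim Q^r/\zeta(r)$. No two of the $\q_i$ are parallel, so for $d\in\N$
and $i\neq j$ the homomorphism $X\mapsto(dX\q_i,dX\q_j)$ is onto
$\T^m\times\T^m$. Hence, for each $d$, the variables $f(dX\q_i)$ are pairwise
independent and identically distributed.

Sorting the vectors $\q$ by the greatest common divisor of their entries, we
write the average in the theorem as
\begin{equation}\label{eq:gcd}
\sum_{d=1}^\infty\frac1{Q^r}\sum_{i\le\Pi(Q/d)}f(dX\q_i).
\end{equation}
By Etemadi's theorem, the $d$th term tends to $d^{-r}/\zeta(r)$ almost
everywhere, and these limits sum to $1$. The $d$th term is also at most
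$d^{-r}M_d$ for every $Q$, where
\[
M_d=\sup_N\frac1N\sum_{i\le N}f(dX\q_i).
\]
Proposition~\ref{prop:maximal} gives $\EE\min\{1,d^{-r}M_d\}\ll d^{-r}\log(2d)$,
which is summable because $r\ge2$. So $\sum_dd^{-r}M_d<\infty$ almost
everywhere, and dominated convergence allows us to pass to the limit
in~\eqref{eq:gcd} term by term.
\end{proof}

\end{document}
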